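\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\far}{\one_{\rm far}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Uniqueness on regular trees is undecidable}
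\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a spin system on the regular tree of degree $b+1\ge3$, with finitely many spin values and a symmetric interaction matrix $M$ whose entries are strictly positive. Can one tell from $M$ whether the Gibbs measure is unique? Exact criteria are known for two-spin systems and for Potts models. We show that there is no general one.
\begin{itemize}
\item For every $b$, uniqueness is undecidable for positive integer matrices of a fixed size.
\item Every effectively closed subset of $[0,1]$ is the non-uniqueness set of a family $M_\lam$ whose entries are rational quadratic polynomials in $\lam$. In particular, such a family can have a single critical point which is not a computable number.
\item There are positive interactions with several Gibbs measures for which the tree recursion has just one solution taking finitely many values. Thus non-uniqueness need not be witnessed by periodic solutions of any period.
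\end{itemize}
\end{abstract}

\section{Introduction}

Consider the infinite tree in which every vertex has $b+1$ neighbours, where $b\ge2$, and let each vertex carry a spin from a finite set $\Sigma$. A {\em spin system} $(A,w)$ consists of a symmetric matrix $A$ and a weight vector $w$, both indexed by $\Sigma$ and strictly positive. A configuration $\sigma$ on a finite subtree has weight
\[
\prod_v w(\sigma_v)\prod_{u\sim v}A(\sigma_u,\sigma_v),
\]
and Gibbs measures are defined from these weights in the usual way \cite{Ge}. When only a matrix is given, $w\equiv1$.

Let $T_b$ be the rooted $b$-ary tree. We write $o$ for its root, $|v|$ for the depth of $v$, and $v1,\ldots,vb$ for the children of $v$. A {\em field} is a strictly positive vector in the range of $A$, and proportional fields are identified. The {\em tree recursion} is the multilinear map
\[
F(f_1,\ldots,f_b)=A(wf_1\cdots f_b),
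\]
where vectors are multiplied pointwise.

\begin{Definition}
A {\bf solution} is an assignment of fields $(f_v)_{v\in T_b}$ with $f_v\propto F(f_{v1},\ldots,f_{vb})$ for all $v$. We denote by $\K$ the set of root fields of solutions.
\end{Definition}

The Gibbs measure is unique exactly when $\K$ is a single point (Lemma \ref{lem:K}).

For two spin values, monotonicity reduces the uniqueness problem to counting the solutions which depend only on the parity of $|v|$. This is a finite algebraic problem, and for antiferromagnets its answer also locates the threshold for approximate counting; see \cite{GSV} and the references there. With more spin values, progress has been made one model at a time. Proper colourings were treated in \cite{BW,Jo}. The threshold for the antiferromagnetic Potts model was found in special cases in \cite{GGY,dBBR,BdBBR}, and in general by Wu, Xu and Yang \cite{WXY}. Even there the answer is given by the parity-dependent solutions, with the one exception of frozen colourings with $b+1$ colours.

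To our knowledge it has remained open whether any effective criterion covers all spin systems. Undecidability is known for some other questions about phase diagrams, for instance those of quantum systems on $\Z^2$ at zero temperature \cite{BCW}; see \cite{PCGPW} for a survey. Constructions in the plane can draw on the undecidability of the tiling problem \cite{Be}. On a tree the tiling problem is decidable, and a positive interaction has no hard constraints at all.

\begin{Definition}
A set $Z\subseteq[0,1]$ is {\bf effectively closed} if some algorithm lists open intervals with rational endpoints whose union meets $[0,1]$ in $[0,1]\setminus Z$.
\end{Definition}

\begin{Theorem}\label{thm:main}
Let $b\ge2$ and let $Z\subseteq[0,1]$ be effectively closed. There is a symmetric matrix $M_\lam$, whose entries are polynomials in $\lam$ of degree at most $2$ with rational coefficients, positive on $[0,1]$, with the following property. For $\lam\in[0,1]$, the system $M_\lam$ has more than one Gibbs measure on the $(b+1)$-regular tree if and only if $\lam\in Z$.
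\end{Theorem}

Take $Z=\{0\}\cup\{1/n:\text{the $n$'th Turing machine does not halt}\}$ and clear the denominators of $M_{1/n}$. This gives:

\begin{Corollary}\label{cor:undec}
For every $b\ge2$ there is an $N$ such that no algorithm decides, given a symmetric $N\times N$ matrix of positive integers, whether it has a unique Gibbs measure on the $(b+1)$-regular tree.
\end{Corollary}

One may also take $Z=[\lam_c,1]$, where $\lam_c$ is a non-computable limit of a computable increasing sequence of rationals. The family then has one critical point, and it cannot be computed. Taking for $Z$ the Cantor set gives an extreme form of the non-monotonicity of uniqueness, of which earlier examples appear in \cite{BHW}. Another consequence is that finite systems of fixed point equations do not detect non-uniqueness.

\begin{Corollary}\label{cor:aper}
For every $b\ge2$ there is a symmetric matrix of positive integers which has more than one Gibbs measure, but exactly one solution taking finitely many values.
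\end{Corollary}

The system $M_\lam$ is a weakly coupled product of three parts. In Section \ref{sec:label} we build a system whose fields can carry discrete labels. In Section \ref{sec:reg} these labels steer the magnetizations of high temperature Ising models, and the magnetizations record a computation. A linear functional of the field detects errors in the computation, and in Section \ref{sec:pen} we show that its average effect has a definite sign. The third part, in Section \ref{sec:marg}, is a spin with a marginally stable phase. Errors of any size destroy this phase, and its loss destroys the labels. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:open} lists some open problems.

Several ingredients are borrowed. Simulating machines by piecewise affine maps goes back to \cite{Mo,KCG}, and undecidability for contracting affine systems to \cite{Du}. Reading polynomials off tensor powers is standard for probabilistic automata, see e.g.\ \cite{BC}. Our overlapping digit expansions use the covering property of the blenders of \cite{BD}. Sly \cite{Sl} used an additional heavy spin to suppress an ordered phase on the tree, and the background spins of Section \ref{sec:label} play a similar role.

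\section{Tree recursions and polynomial recursions}\label{sec:pre}

Let $\K_0$ be the set of fields $Az$ with $z\ge0$, $z\ne0$, and let $\K_{n+1}=F(\K_n,\ldots,\K_n)$. These sets are compact and decrease to $\K$. The {\em product} of spin systems is formed by taking the tensor products of their matrices and of their weights.

\begin{Lemma}\label{lem:K}
The Gibbs measure is unique if and only if $\K$ is a single point. For a product system, every element of $\K$ is a finite positive combination of tensor products of elements of the sets $\K$ of the factors.
\end{Lemma}

\begin{proof}
If $\K$ is a point, the fields produced by distant boundary conditions converge to it uniformly, and this determines all finite dimensional marginals. Conversely, placing solutions on the $b+1$ branches at a vertex defines a Gibbs measure \cite[Chapter 12]{Ge}. Its marginal at that vertex is proportional to $wf_1\cdots f_{b+1}$, and so changes with $f_1$.

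By multilinearity, an element of $\K_n$ is a positive combination of fields produced by boundary configurations. In a product system these are tensor products of elements of the sets $\K_n$ of the factors. Let $n\to\infty$ and use Carath\'eodory's theorem.
\end{proof}

Rational weights can be removed without changing the recursion: scale them to integers and replace each spin $s$ by $w(s)$ copies. So in Theorem \ref{thm:main} we may use rational weights which do not depend on $\lam$.

\begin{Lemma}\label{lem:poly}
Let $Z$ be effectively closed. There are $m$ and nonnegative polynomials $R_0(\lam,x)$ and $R_1(x,x')$, $x,x'\in\R^m$, with rational coefficients and with $R_0$ quadratic in $\lam$, such that the equations
\begin{equation}\label{eq:orbit}
R_0(\lam,x_0)=0,\qquad R_1(x_n,x_{n+1})=0\quad(n\ge0)
\end{equation}
can be satisfied in $[-1,1]^m$ if $\lam\in Z$, and cannot be satisfied in $\R^m$ if $\lam\in[0,1]\setminus Z$.
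\end{Lemma}

\begin{proof}
Take a machine which reads binary digits one at a time while listing the intervals, and halts once the closed dyadic interval determined by the digits lies in a listed interval. On any binary expansion of $\lam$ it runs forever if and only if $\lam\in Z$. We may take it to be a counter machine \cite{Mi}.

Describe a configuration by the instruction number, a real $y$ which initially equals $\lam$, and a number $c=2^{-j}$ for each counter with value $j$. A counter is changed by halving or doubling $c$, and tested by the alternative $c=1$ or $c\le1/2$. A digit is read by the alternative ($y\le1/2$, $y'=2y$) or ($y\ge1/2$, $y'=2y-1$). Halting configurations have no successor.

Thus one step is a finite disjunction of conjunctions of rational linear equations and weak inequalities. Replace each inequality $L\ge0$ by $L=\sigma^2$, where $\sigma$ is a new coordinate of $x'$. Then replace conjunctions by sums of squares and disjunctions by products. This defines $R_1$. Let $R_0$ be the squared distance to the initial configuration. All coordinates can be kept uniformly bounded along runs, so a rescaling completes the proof.
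\end{proof}

\section{A spin system that labels the tree}\label{sec:label}

Take the directed multigraph on $\Z_2\times\Z_b\times\Z_b$ with arcs $(\iota,c,j)\to(\iota+1,j,j')$. Let $\T$ be a finite cover of it whose underlying undirected graph has girth greater than $8$; such a cover exists because free groups are residually finite. The vertices of $\T$ are called {\em types}. Each has $2b$ neighbours.

A type over $(\iota,c,j)$ has {\em parity} $\iota$, {\em colour} $j$ and {\em class} $(\iota,j)$. The $b$ out-neighbours of a type $\tau$, in any order, form a {\em family} with {\em parent} $\tau$. A family contains one type of each colour, and its parent is its only common neighbour. Every member of a family determines the class of the parent.

\begin{Lemma}\label{lem:single}
Suppose that nonempty sets $S_v\subseteq\T$, $v\in T_b$, are such that every element of $S_{v1}\times\cdots\times S_{vb}$ is a family and $S_v$ is the set of their parents. Then every $S_v$ is a singleton.
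\end{Lemma}

\begin{proof}
If two children of $v$ had two types each, these four types and four parents would form a closed non-backtracking walk of length $8$. So some child has a single type, and all elements of $S_v$ have a common neighbour. This holds for every $v$. But two distinct elements of $S_{vi}$ would be joined by a non-backtracking path of length $4$, through a type of a sibling of $vi$. This contradicts the girth.
\end{proof}

\begin{Proposition}\label{prop:D}
For every $\kappa'\in(0,1/2)$ there are a spin system $D$, linearly independent fields $h_\tau\in\K$ $(\tau\in\T)$ and a linear functional $p_D$ on the range of its matrix, all rational, with the properties below. The spins of $D$ are divided into {\em signal} and {\em background} spins, and one background spin is denoted by $*$.
\begin{enumerate}
\item[(D1)] If $(\tau_i)$ is a family with parent $\tau$, then $F(h_{\tau_1},\ldots,h_{\tau_b})\propto h_\tau$. There are norms on the tangent spaces of projective space at the points $h_\tau$ for which each of the $b$ partial derivatives of $F$ at such a tuple has norm less than $1/b$.
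\item[(D2)] If $f_1,\ldots,f_b\in\K$, then $p_D(F(f_1,\ldots,f_b))\ge0$. Equality holds if and only if $f_i\propto h_{\tau_i}$ for a family $(\tau_i)$.
\item[(D3)] For each class $c$ there is a rational function $\chi_c$ on the spins such that, for every family, $A(\chi_cwh_{\tau_1}\cdots h_{\tau_b})$ equals $F(h_{\tau_1},\ldots,h_{\tau_b})$ if the parent has class $c$, and equals $0$ otherwise.
\item[(D4)] There is an $n$ for which the following holds. On the $b$-ary tree of depth $n$, fix arbitrary spins at the leaves and at an additional parent of the root. At every other vertex multiply the weights by factors in $[1,2]$, such that each background factor is at least $1+\kappa'$ times each signal factor at that vertex. Then the root has spin $*$ with probability at least $1-\kappa'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The notation introduced in this proof is local to it.

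\step{Step 1: The system.} The function $\gamma(a)=(1+a)^b/a^{b-1}$ on $(0,\infty)$ has its minimum at $b-1$ and is increasing after it. Fix a rational $a>b-1$ with $\gamma:=\gamma(a)<(1+\kappa')\gamma(b-1)$. Put $\rho=b/(1+a)<1$ and $K=8b^2\gamma^2$.

Let $\zeta$ be a small positive rational, and let $\eta$ be a positive rational which is small in terms of $\zeta$. The symbol $o(1)$ refers to this regime. Let $B$ be the undirected adjacency matrix of $\T$, and let $G$ be a symmetric invertible matrix with positive rational entries within $\zeta$ of those of $B$. Call a nonempty set $S\subseteq\T$ {\em wrong} if $|S|\le b$ and $S$ is not a family. Each spin $s$ is given by a vector $\ba_s\in\R\times\R^\T$:
\[
\begin{array}{lll}
\text{spin}&\ba_s&w(s)\\ \hline
\tau\in\T&(0,Ge_\tau)&\gamma_\tau=\gamma+o(1)\\
{*}&(1,\one)&\eta\\
S\text{ wrong}&(\zeta,\one_S+\zeta\one)&\eta K/\zeta\\
\beta\in\mathcal B&(1,\beta)&\eta\zeta
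\end{array}
\]
The first row lists the signal spins. The set $\mathcal B$ is a fixed finite rational grid in $[1,2]^\T$ such that the tensors $(1,\beta)^{\otimes(b+1)}$ span all symmetric tensors of order $b+1$. Put
\[
A(s,s')=\ba_s\cdot J\ba_{s'},\qquad J={\rm diag}(\eta^{-1},G^{-1}).
\]
All entries of $A$ are positive, and $A(s',s)\le3A(s',*)$ for all $s,s'$.

We identify $y=(t,x)\in\R\times\R^\T$ with the vector $s\mapsto\ba_s\cdot y$ in the range of $A$. Then
\[
F(y_1,\ldots,y_b)=J\,W(y_1,\ldots,y_b,\cdot),\qquad W=\sum_sw(s)\,\ba_s^{\otimes(b+1)}.
\]
Write $x(S)=\sum_{\sigma\in S}x(\sigma)$ and $|x|=x(\T)$. The coefficients of $F$ are within $o(1)$ of those of the {\em limit map}
\begin{equation}\label{eq:limit}
t'=\prod_i(t_i+|x_i|)+K\sum_{S\text{ wrong}}\prod_ix_i(S),\qquad x'=\gamma\prod_iBx_i.
\end{equation}
Normalized by $t+|x|=1$, the columns $J\ba_s$ are within $o(1)$ of the standard simplex, on which $t'\ge1$. So on $\K_1$ we may normalize by $t=1$, and then $x$ is within $o(1)$ of $\{x\ge0,\ |x|\le2b\gamma\}$. Subsequential limits of solutions are therefore bounded nonnegative solutions of (\ref{eq:limit}). We call the latter {\em limit solutions}.

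\step{Step 2: Limit solutions.} Let $U$ be the sum of $\prod_ix_i(\sigma_i)$ over the tuples $(\sigma_i)$ which are not families. With the normalization $t=1$, (\ref{eq:limit}) gives
\begin{equation}\label{eq:mediant}
|x'|\le\frac{\gamma\prod_i|x_i|+2b\gamma U}{\prod_i(1+|x_i|)+KU}
=(1-u)\,\gamma\prod_i\frac{|x_i|}{1+|x_i|}+\frac{u}{4b\gamma},
\end{equation}
where $u=KU/(\prod_i(1+|x_i|)+KU)$. Since $\gamma(r/(1+r))^b<r$ for $r>a$, taking suprema shows that $|x|\le a$ throughout a limit solution. Put $\alpha=a-|x|$. Then (\ref{eq:mediant}) gives a constant $C_1\ge2$ with
\begin{equation}\label{eq:deficit}
U+\sum_i\alpha_i\le C_1\alpha'.
\end{equation}
If $\alpha=0$ at a vertex, then $\alpha=U=0$ in its whole subtree, and Lemma \ref{lem:single} applies to the supports. So $x=ae_\tau$ for some $\tau$, and the children carry $(ae_{\tau_i})$ for the family of $\tau$. By compactness this remains approximately true when $\alpha$ is small.

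\step{Step 3: The derivative at a family.} Near $ae_\tau$ use the coordinates $\alpha$ and $x^\perp=(x(\sigma))_{\sigma\ne\tau}$. For the limit map, $x'^\perp$ vanishes whenever all $x_i^\perp$ vanish, and $\partial\alpha'/\partial\alpha_i=\rho/b$ at the family.

Call $\sigma\ne\tau$ {\em special at $\tau$} if it is adjacent to an out-neighbour of $\tau$. For $\sigma'\ne\tau$, the derivative $\partial x'(\sigma')/\partial x_i(\sigma)$ at the family vanishes unless $\sigma'$ is adjacent to $\sigma$ and to every $\tau_j$, $j\ne i$. In that case $\sigma'$ is special at $\tau$. Also $\sigma$ is not special at $\tau_i$, since otherwise a non-backtracking path of length $4$ would join it to $\tau_j$.

Measure $x^\perp$ by a weighted $\ell^1$ norm, with a small weight on special coordinates and weight $1$ on the others. We can then make
\[
\Vert\partial x'^\perp/\partial x_i^\perp\Vert<\vartheta:=\min\{\rho/(4b),\,1/(bC_1^2)\}.
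\]
Choose $C_2$ with $\Vert\partial\alpha'/\partial x_i^\perp\Vert<C_2$, and put $L=4bC_2/\rho$. Then
\begin{equation}\label{eq:L}
L\vartheta+C_2\le L\rho/(2b).
\end{equation}
Hence each partial derivative has norm at most $\rho/b$ for the norm $|\alpha|+L\Vert x^\perp\Vert$.

In a limit solution, (\ref{eq:deficit}) shows that the descendants of a vertex stay close to families for $n=\log_{C_1}(1/\alpha)-O(1)$ generations. So $\Vert x^\perp\Vert=O((b\vartheta)^n)=O(\alpha^2)$. Fix $\alpha_1>0$ so small that, in limit solutions, $\alpha\le2\alpha_1$ implies that $x$ is close to some $ae_\tau$ and
\begin{equation}\label{eq:cone}
L\Vert x^\perp\Vert\le\alpha/2.
\end{equation}

\step{Step 4: Proof of (D1) and (D3).} Consider the equations
\begin{equation}\label{eq:fix}
W(h_{\tau_1},\ldots,h_{\tau_b},\cdot)=(1+a)^bJ^{-1}h_\tau\qquad(\tau\in\T),
\end{equation}
where $h_\tau=(t_\tau,x_\tau)$ and $x_\tau(\tau)=a$. The unknowns are $x_\tau^\perp$, $t_\tau$ and $\gamma_\tau$. Multiplied by $J$, these equations have a limit, which is solved by $(0,1,\gamma)$. The Jacobian there is block triangular in these three groups of unknowns. Up to a scalar, the first two diagonal blocks are the identity minus a contraction, of norm at most $b\vartheta$ and $\rho$ respectively. The third is a nonzero scalar. By the implicit function theorem, (\ref{eq:fix}) has a solution within $o(1)$ of the limiting one.

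We next make the data rational. In the basis consisting of $(1,0)$ and the $h_\tau$, (\ref{eq:fix}) is a homogeneous linear system with rational coefficients for the entries of the symmetric forms $W$ and $J^{-1}$. Approximate these entries by a rational solution, and approximate the basis by a rational basis. This gives rational $W$, $J$ and $h_\tau$, arbitrarily close to the old ones, which satisfy (\ref{eq:fix}). The rational tensors $\ba_s^{\otimes(b+1)}$ span, so the new $W$ comes from positive rational weights arbitrarily close to the old ones. We take these changes negligible in terms of $\zeta$ and $\eta$. This defines $D$.

Now (D1) follows from Step 3. The contraction holds on neighbourhoods which do not depend on $\zeta$ and $\eta$. So iterating $F$ along families, starting from the points $J(a\ba_\tau+\eta\ba_*)\in\K_0$, converges to the $h_\tau$. Hence the $h_\tau$ are fields and belong to $\K$.

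For a class $c$ define a symmetric form $W_c$ on tuples of the above basis vectors. It equals $W$ if at least $b$ of the $b+1$ entries are vectors $h_\sigma$ with $\sigma$ an out-neighbour of a type of class $c$, and it equals $0$ otherwise. By the spanning property, $W_c=\sum_s\chi_c(s)w(s)\ba_s^{\otimes(b+1)}$ for some rational $\chi_c$. Since $b\ge2$, this gives (D3).

\step{Step 5: Proof of (D2).} Let $p_D$ be a rational functional which vanishes on all $h_\tau$ and is within $o(1)$ of $at-|x|$. From now on $t=1$, $\alpha=p_D(y)$, and $x^\perp$ is measured from $h_\tau$. On the compact set $\mathcal N=\{y\in\K:\alpha\le\alpha_1\}$ put $\psi=L\Vert x^\perp\Vert-\alpha$. By Step 2 and (\ref{eq:cone}), $\alpha\ge-o(1)$ and $\psi\le o(1)-\alpha/2$ on $\mathcal N$.

Suppose that $y'=F(y_1,\ldots,y_b)\in\mathcal N$ has $\psi'\ge0$, where $y_i\in\K$. Then $\alpha'=o(1)$, so $(y_i)$ is within $o(1)$ of a family and $y_i\in\mathcal N$. The mean value theorem gives numbers $\rho_i=\rho/b+o(1)$ such that
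\begin{equation}\label{eq:mvt}
\Big|\alpha'-\sum_i\rho_i\alpha_i\Big|\le C_2\sum_i\Vert x_i^\perp\Vert,\qquad
\Vert x'^\perp\Vert\le\sum_i\big(\vartheta\Vert x_i^\perp\Vert+o(1)|\alpha_i|\big).
\end{equation}
By (\ref{eq:L}), $\psi'\le\sum_i(\rho/b+o(1))\psi_i$. As $\rho<1$, the maximum of $\psi$ cannot be positive. So $\alpha\ge L\Vert x^\perp\Vert$ on $\mathcal N$, and $\alpha\ge0$ on $\K$.

If $\alpha'=0$, then (\ref{eq:mvt}) applies and gives $0\ge\sum_i(\rho_i-C_2/L)\alpha_i$. Hence all $\alpha_i$ and $x_i^\perp$ vanish, which proves (D2).

\step{Step 6: Proof of (D4).} The factors divide the bound (\ref{eq:mediant}) by at least $1+\kappa'$. By the choice of $\gamma$,
\[
\sup_{r>0}\ \frac{\gamma}{1+\kappa'}\cdot\frac{r^{b-1}}{(1+r)^b}<1.
\]
So the limit map brings $|x|$ below $1/(4b\gamma)$ in boundedly many generations. After that $|x'|\le2b\gamma\max_i|x_i|^b$ at least halves it in each generation. For $D$ itself it follows that $\Vert x\Vert_1\le1/(6b\gamma)$ after boundedly many generations, and from then on
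\[
\Vert x'\Vert_1\le3b\gamma\max_i\Vert x_i\Vert_1^b+C_\zeta\eta.
\]
For large $n$ the children of the root therefore have $\Vert x_i\Vert_1\le3C_\zeta\eta$. The mass $w(s)\prod_i(\ba_s\cdot y_i)$ is then $\eta(1+o(1))$ for $s=*$, it is $O(\eta\zeta)$ for the other background spins, and it is $O((C_\zeta\eta)^b)$ for signal spins. Since $A(s',s)\le3A(s',*)$, the root has spin $*$ with probability $1-o(1)$.
\end{proof}

\section{Writing a computation on the tree}\label{sec:reg}

Fix $m,R_0,R_1$ as in Lemma \ref{lem:poly}, and let $N_0\ge2$ bound the degrees of the polynomials. Put
\[
\theta=\frac1{2b},\qquad\mathcal D=\{i\theta^2/4:\ i\in\Z,\ |i|\le4/\theta^2\}^m\subseteq[-1,1]^m.
\]
The elements of $\mathcal D$ are called {\em digits}. Fix a surjection $\Z_b^{k_0}\to\mathcal D$, and let $k=1+bk_0$.

From now on $(A,w_0)$ denotes the product of $k$ copies of $D$ and $2mN_0$ Ising models, each with spins $\omega=\pm1$, matrix $1+\theta\omega\omega'$ and equal weights. Its recursion is $F_0$. The copies of $D$ consist of a {\em leading} copy and $b$ {\em blocks} of $k_0$ copies, indexed by $\Z_b$.

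A vector $\bt\in\T^k$ has the parity and the colour of its leading type. If its colour is $j$, its {\em digit} is the one encoded by the colours in block $j$. A tuple $(\bt_i)$ is a family if it is one in each copy. Each copy may distribute its family among the children in any order. Consequently:
\begin{equation}\label{eq:free}
\begin{array}{l}
\text{every $\bt$ is the parent of a family in which the children}\\
\text{of colours $0,\ldots,b-1$ have any prescribed digits.}
\end{array}
\end{equation}

Normalize the entries of each $h_\tau$ to sum to $1$. For $u=(u^0,u^1)\in\R^m\times\R^m$, with coordinates $u_r$, put
\[
h_{\bt,u}=\bigotimes_{j=1}^kh_{\tau^j}\otimes\prod_{r=1}^{2m}\prod_{l=1}^{N_0}\frac{1+\theta u_r\omega_{r,l}}2.
\]
Let $p=\sum_{j=1}^kp_j$, where $p_j$ applies $p_D$ in the $j$'th copy of $D$ and sums the entries in all other factors. Thus $p(h_{\bt,u})=0$. We call $(h_{\bt_1,0},\ldots,h_{\bt_b,0})$ a {\em base tuple} if $(\bt_i)$ is a family.

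\begin{Lemma}\label{lem:base}
For the system $(A,w_0)$ and $f_1,\ldots,f_b\in\K$ we have $p(F_0(f_1,\ldots,f_b))\ge0$, with equality exactly at base tuples. In suitable norms $\Vert\cdot\Vert_{\bt}$, each partial derivative of $F_0$ at a base tuple has norm less than $1/b$.
\end{Lemma}

\begin{proof}
For an Ising factor, $\K$ consists of the constant field, since $b\theta<1$. The inequality now follows from Lemma \ref{lem:K} and (D2).

Suppose that equality holds. Extend the $f_i$ to a solution, and write them as positive combinations of products. By multilinearity and (D2), every tuple of these products is a base tuple. So $p(f_i)=0$, and the argument propagates down the tree. The $h_{\bt,0}$ are linearly independent, so in each copy the sets of types which occur satisfy the hypothesis of Lemma \ref{lem:single}. Hence $(f_i)$ is a base tuple.

For the derivative, split the range in each factor into the line of the base field and the space of vectors with sum $0$. The map $f_i\mapsto F_0(f_1,\ldots,f_b)$ is a tensor product of linear maps. It is block triangular, with blocks indexed by the set $J$ of factors in which the second summand is taken. Normalize the block $J=\emptyset$ to be $1$; the other blocks make up the derivative. By (D1) and $\theta<1/b$, its diagonal blocks have norm less than $1/b$ in the projective tensor norms. Sum these norms with weights $C^{|J|}$, with $C$ large.
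\end{proof}

We now let the labels act on the Ising spins. If $\bt$ has parity $\iota$, call $u^\iota$ the {\em input} and $u^{1-\iota}$ the {\em output}. Let ${\bf d}\in\R^{2m}$ be the digit of $\bt$ on the input coordinates and $0$ on the output coordinates. It is a function ${\bf d}({\bf c})$ of the vector ${\bf c}$ of classes of $\bt$. For a small rational $\delta>0$ define positive weights
\[
w_\delta=w_0\cdot\Big(1+\sum_{\bf c}\prod_{j=1}^k\chi_{c_j}(s_j)\Big[\prod_{r,l}\big(1+\delta\,{\bf d}({\bf c})_r\,\omega_{r,l}\big)-1\Big]\Big),
\]
where $s_j$ is the spin of the $j$'th copy of $D$. Let $F_\delta$ be the recursion of $(A,w_\delta)$. By (D3), for a family $(\bt_i)$ with parent $\bt$, only the class vector of $\bt$ contributes. Hence $F_\delta(h_{\bt_1,u_{(1)}},\ldots,h_{\bt_b,u_{(b)}})\propto h_{\bt,u}$, where coordinatewise
\begin{equation}\label{eq:reg}
\artanh u=\artanh(\delta{\bf d})+\sum_i\artanh(\theta u_{(i)}).
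\end{equation}
Let $\LL=\{h_{\bt,u}:\Vert u\Vert_\infty\le3\delta\}$. For small $\delta$, $F_\delta$ maps every tuple from $\LL$ whose types form a family into $\LL$.

Put $\delta'=\theta\delta/4$, $x^{\rm in}=\theta u^\iota/\delta'$ and $x^{\rm out}=u^{1-\iota}/\delta'$. When the leading type of $\bt$ lies over $(\iota,c,j)$, define the {\em loss}
\[
\ell_\lam(h_{\bt,u})=\begin{cases}
\Vert x^{\rm in}\Vert_2^2&\text{if }j\ne0,\\
R_0(\lam,x^{\rm out})&\text{if }j=0,\ c\ne0,\\
R_1(x^{\rm in},x^{\rm out})&\text{if }j=c=0.
\end{cases}
\]
The $h_{\bt,0}$ are linearly independent, and each $u_r$ is repeated $N_0$ times. So $\ell_\lam$ extends to a {\em linear} functional on the range of $A$, with coefficients which are rational quadratic polynomials in $\lam$. It is nonnegative on $\LL$.

Call a solution of $F_\delta$ {\em perfect} if all its fields lie in $\LL$ and have zero loss, and the types of the children of every vertex form a family.

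\begin{Lemma}\label{lem:perfect}
For all small $\delta>0$ and all $\lam\in[0,1]$, a perfect solution exists if and only if $\lam\in Z$.
\end{Lemma}

\begin{proof}
Call the child of colour $0$ the {\em heir}. The input coordinates of a child are the output coordinates of its parent, and conversely. In a perfect solution the other children have input $0$. So by (\ref{eq:reg}), $x^{\rm in}$ of the heir equals $x^{\rm out}$ of its parent. Start at a vertex of nonzero colour and follow the heirs. Their vectors $x^{\rm out}$ satisfy (\ref{eq:orbit}), so $\lam\in Z$.

Conversely, let $(x_n)$ satisfy (\ref{eq:orbit}) in $[-1,1]^m$. We build a perfect solution from the root down, starting with a nonzero colour, digit $0$ and $u=0$. In the sup norm, we keep each input at most $\delta$ and within $\theta^2\delta/4$ of $\delta$ times the digit, and each output at most $\theta\delta$.

Given $v$, let the input of its heir be the output of $v$ divided by $\theta$, and give the other children input $0$. The heir receives $x^{\rm out}=x_{n+1}$ if $v$ is an heir which received $x_n$, and $x^{\rm out}=x_0$ if $v$ has nonzero colour. The children of colours $2,\ldots,b-1$ receive output $0$. Now (\ref{eq:reg}) determines the output $u'$ of the child of colour $1$, and
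\[
\theta\Vert u'\Vert_\infty\le\theta^2\delta/4+\theta\delta'+O(\delta^3)\le\theta^2\delta.
\]
Finally use (\ref{eq:free}) to give each child a digit which approximates its input divided by $\delta$.
\end{proof}

\section{Errors are penalized on average}\label{sec:pen}

We regard a functional $p$ also as a function on spins, by $p(s)=p(A(\cdot,s))$. Then $p(Az)=\sum_sp(s)z(s)$. We write $\osc$ for the maximum minus the minimum.

Let $(z_v)_{v\in T_b}$ be {\em any} positive probability vectors on the spins of $(A,w_\delta)$, and put
\[
f_v=Az_v,\qquad e_v=\osc\log\frac{z_v}{w_\delta f_{v1}\cdots f_{vb}},\qquad P_v(t,s)=\frac{A(t,s)z_v(s)}{f_v(t)}.
\]
So $e_v$ measures the failure of the recursion at $v$. Fix a spin $t_o$. Given $t_v$, draw a spin from $P_v(t_v,\cdot)$ and let all $t_{vi}$ equal it. Define
\[
\beta_v=\E\,[\,p(t_v)/f_v(t_v)\,].
\]
Distances between fields are taken after normalizing their entries to sum to $1$. Let $d_v$ be the minimum of $\Vert f_v-h_{\bt,u}\Vert_{\bt}$ over $\LL$, and let $\Delta_v$ be the distance from $(f_{v1},\ldots,f_{vb})$ to the set of base tuples. Call $v$ {\em far} if $\Delta_v>r_1$, where $r_1$ is chosen below.

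For a finite subtree $S\ni o$ write $\av X=\sum_{v\in S}b^{-|v|}X_v$. Let $\partial S$ be the set of vertices outside $S$ whose parent is in $S$. Since $\sum_{v\in\partial S}b^{-|v|}=1$, for $X\ge0$ we have
\begin{equation}\label{eq:shift}
\sum_{v\in S}b^{-|v|}\,\frac1b\sum_iX_{vi}\le\av X+\sup X.
\end{equation}

\begin{Proposition}\label{prop:pen}
There is an $r_1>0$ such that for every small $\delta>0$ there are constants $c,C>0$ and a rational $\mu>0$ with the following property. For all $\lam\in[0,1]$ the functional $q=p+\mu\ell_\lam$ satisfies $\Vert q-p\Vert\le1$, and for all $(z_v)$, $t_o$ and $S$,
\[
\av{q(f)\beta}\ge c\,\av{d+\far+|q(f)|}-C\av e-C.
\]
\end{Proposition}

\begin{proof}
{\bf Step 1: The unperturbed system.} Let $\bar z_v$ be the law of $t_v$ divided by $f_v$, and let $\bar f_v=A\bar z_v$. Then $\beta_v=p(\bar f_v)$ and $\bar z_{vi}=z_v\bar f_v/f_{vi}$. When $\delta=0$ and $e\equiv0$ we get
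\begin{equation}\label{eq:updown}
z_v\propto w_0\prod_if_{vi},\qquad\bar z_{vi}\propto w_0\bar f_v\prod_{j\ne i}f_{vj},\qquad\sum_s\bar z_v(s)f_v(s)=1.
\end{equation}
Let $\mathcal C$ be the compact set of all systems $(z_v,\bar z_v)$ satisfying (\ref{eq:updown}) on the tree in which every vertex has $b$ children and a parent. In such a system all $f_v$ and $\bar f_v$ belong to $\K$. By Lemma \ref{lem:base}, $\beta_v\ge0$ and $p(f_v)\ge0$, and $p(f_v)=0$ if and only if $\Delta_v=0$.

Denote by $v',v'',v'''$ the first three ancestors of $v$, and suppose that $\beta_v=0$. Then $\bar f_{v'}$ and the fields of the siblings of $v$ form a base tuple. So $\beta_{v'}=0$, and this continues upwards. In particular $\Delta=0$ at the siblings of $v''$.

We claim that $\Delta_{v''}>0$. Otherwise $\Delta_{v'}=0$ as well. Let $\tau,\tau',\pi,\pi'$ be the leading types of $f_{v''},f_{v'},\bar f_v,\bar f_{v'}$. Let $\sigma$ and $\sigma'$ be the leading types of the fields at a sibling of $v'$ and a sibling of $v$. Then $\T$ contains the closed walk
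\[
\tau\to\tau'\to\sigma'\leftarrow\pi\to\pi'\to\sigma\leftarrow\tau.
\]
A closed walk shorter than the girth crosses each arc equally often in the two directions. This one has four forward steps and two backward steps, which proves the claim. Applied at $v'$, the claim gives $\Delta_{v'''}>0$.

By compactness, for every small $r_1$ there is a $c_1>0$ such that the following hold in $\mathcal C$. If $\Delta_v\ge r_1$, then $p(f_v)>2c_1$. If $\beta_v\le c_1$, then $\Delta>r_1$ at $v''$ and $v'''$, and $\Delta<r_1$ at the siblings of $v''$.

\step{Step 2: Regular vertices.} Call $v\in S$ {\em regular} if $|v|\ge R$, the ball of radius $R$ around $v$ lies in $S$, and $e\le r$ on this ball. Call a regular vertex {\em exceptional} if $\beta_v\le c_1$. Let $\varsigma>0$. Take $R$ large, $r$ and $\delta$ small, and then $\mu$ small in terms of $\delta$. By Step 1 and compactness, every regular vertex satisfies:
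\begin{itemize}
\item $q(f_v)\ge-\varsigma$ and $\beta_v\ge-\varsigma$;
\item if $v$ is far, then $q(f_v)\ge c_1$;
\item if $v$ is exceptional, then $v'''$ is far and $v''$ is its only far child.
\end{itemize}
Put $V=\av\far$. A far vertex is the third ancestor of at most $b^2$ exceptional vertices. So the exceptional vertices have total weight at most $V/b\le V/2$.

We write ${\rm Err}$ for terms bounded by $C(\av e+1)$, where $C$ may depend on all the parameters just chosen. The irregular vertices have total weight ${\rm Err}$. Constants denoted by $C_0$ do not depend on $\varsigma,R,r,\delta,\mu$ or on the integer $N$ below.

\step{Step 3: Summation.} We take $r_1$ so small that the bound of Lemma \ref{lem:base} persists for $F_\delta$ near the base tuples. If $v$ is not far, the points of $\LL$ closest to the $f_{vi}$ have types which form a family, and $F_\delta$ maps them into $\LL$. Hence, for a constant $\rho<1$,
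\begin{equation}\label{eq:d}
d_v\le\frac\rho b\sum_id_{vi}+C_0(\far(v)+e_v).
\end{equation}
By (\ref{eq:shift}), $\av d\le C_0V+{\rm Err}$.

Since $q\ge0$ on $\LL$, the negative part satisfies $q(f_v)^-\le C_0d_v$. Let $N\le R$. The regular vertices which are far, or have a far descendant fewer than $N$ generations below, have total weight at most $b^NV$. For these we use $q(f_v)^-\le\varsigma$. For the other regular vertices we iterate (\ref{eq:d}) $N$ times. This gives
\[
\av{q(f)^-}\le(\varsigma b^N+C_0\rho^N)V+{\rm Err}.
\]
Let $Q$ be the weighted sum of $q(f_v)^+$ over the regular vertices which are not exceptional. Then $Q\ge c_1V/2-{\rm Err}$. At these vertices $q(f_v)\beta_v\ge c_1q(f_v)^+-C_0q(f_v)^-$, while at exceptional vertices $q(f_v)\beta_v\ge-C_0\varsigma$. Choosing first $N$ large and then $\varsigma$ small, we obtain
\[
\av{q(f)\beta}\ge c_1Q-C_0(\varsigma b^N+\rho^N)V-{\rm Err}\ge\frac{c_1}2Q+\frac{c_1^2}8V-{\rm Err}.
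\]
Since $\av{d+\far+|q(f)|}\le Q+CV+{\rm Err}$, the proposition follows.
\end{proof}

\section{A marginally stable spin}\label{sec:marg}

Let $\nu_0$ and $\nu_1$ be the probability measures with mean $0$ on $\{-1,2\}$ and on $\{-2/3,3\}$ respectively. Both have variance $2$, and their third moments are $2$ and $14/3$. Let $\nu_\chi=(1-\chi)\nu_0+\chi\nu_1$, and write $\E_\chi$ for the expectation over $\xi\sim\nu_\chi$.

The matrix $1+\theta\xi\xi'$ is positive on these four points, and so is the field $1+g\xi$ for $g\in I=[-3/10,4/5]$. With weights $\nu_\chi$, the recursion for $g$ is
\begin{equation}\label{eq:phi}
\varphi_\chi(g_1,\ldots,g_b)=\theta\,\frac{\E_\chi\,\xi\prod_i(1+g_i\xi)}{\E_\chi\prod_i(1+g_i\xi)}
=\frac1b\sum_ig_i+\theta\,\E_\chi[\xi^3]\sum_{i<j}g_ig_j+O(\max_i|g_i|^3).
\end{equation}
It takes values in $[-1/4,3/4]$. It is strictly increasing in each variable, since its derivative is $\theta$ times a covariance of the increasing functions $\xi$ and $\xi/(1+g_i\xi)$. We abbreviate $\varphi_\chi(g,\ldots,g)$ to $\varphi_\chi(g)$.

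\begin{Lemma}\label{lem:fold}
There are $g_*\in(0,1/2)$ and $C_*,c_*,N_*>0$, depending only on $b$, with $\varphi_0(g_*)=g_*$ and $\varphi_0'(g_*)<1$, such that the following hold for small $\kappa$, for $\chi\in[0,\kappa]$ and for $g_\pm=g_*\pm C_*\kappa$.
\begin{enumerate}
\item[(a)] On $I$ we have $\varphi_\chi(g)>g$ if $0\ne g\le g_-$, and $\varphi_\chi(g)<g$ if $g\ge g_+$.
\item[(b)] If $|g_i-g_*|\le(C_*+1)\kappa$ for all $i$, then
\[
\frac{\E_\chi(1+g_*\xi)\prod_i(1+g_i\xi)}{\prod_i(1+g_*g_i/\theta)}=N_*\big(1+c_*\chi+O(\kappa^2)\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
With $r=(1+2g)/(1-g)$ we have $g=(r-1)/(r+2)$ and $b\varphi_0(g)=(r^b-1)/(r^b+2)$. So $\varphi_0(g)-g$ is a positive smooth multiple of
\[
-(b-1)r^{b+1}+(b+2)r^b-(2b+1)r+2(b-1).
\]
This polynomial has a double root at $1$, with second derivative $b(b-1)>0$. By Descartes' rule it has exactly one more positive root, which is simple and greater than $1$. This root defines $g_*$. The function $(\varphi_\chi(g)-g)/g^2$ is smooth in $(\chi,g)$, and for $\chi=0$ its only zero is the simple zero $g_*$. This gives (a).

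For $\chi=0$ and $g_2=\cdots=g_b=g_*$, the ratio in (b) does not depend on $g_1$, because $\varphi_0(g_*)=g_*$. So its derivatives in the $g_i$ vanish at $(g_*,\ldots,g_*)$. Its derivative in $\chi$ there is a positive multiple of $\int(1+g_*\xi)^{b+1}d(\nu_1-\nu_0)$. The signed measure $\nu_1-\nu_0$ lives on four points, annihilates quadratics and is positive on $\xi^3$. It is therefore a positive multiple of the third divided difference, and the integral is positive.
\end{proof}

\begin{Lemma}\label{lem:lyap}
Let $\Sigma$ be a finite set, let $\chi:\Sigma\to[0,\kappa]$ and let $c_0>0$. There are $L,c>0$ such that $\Lambda(g)=-e^{-Lg}/L$ has the following property. If $P$ is a probability vector on $\Sigma$ with entries at least $c_0$, and $g_1,\ldots,g_b:\Sigma\to I$ satisfy $\min_{i,s}g_i(s)\le g_-$, then
\[
\Lambda\Big(\sum_sP(s)\,\varphi_{\chi(s)}(g_1(s),\ldots,g_b(s))\Big)\ge\sum_sP(s)\,\frac1b\sum_i\Lambda(g_i(s))+c\max_{i,s}g_i(s)^2.
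\]
\end{Lemma}

\begin{proof}
Let $\bar\varphi$ be the argument of $\Lambda$ on the left. Let $X=g_i(s)$, with $s\sim P$ and $i$ uniform, and put $a=\max|X|$ and $m_L=-L^{-1}\log\E e^{-LX}$. It suffices to show that $\bar\varphi-m_L\ge c'a^2$. Note that $m_L$ decreases in $L$.

By (\ref{eq:phi}),
\[
\bar\varphi-m_{L_0}=\theta\sum_sP(s)\,\E_{\chi(s)}[\xi^3]\sum_{i<j}g_i(s)g_j(s)+\frac{L_0}2{\rm Var}\,X+O_{L_0}(a^3).
\]
The form ${\rm Var}\,X$ vanishes only when all $g_i(s)$ are equal, and the first form is positive definite on that line. So for large $L_0$ their sum is positive definite, uniformly in $P$. This settles the case $a\le a_0$, for some $a_0>0$ and all $L\ge L_0$.

If $a\ge a_0$, strict monotonicity and Lemma \ref{lem:fold}(a) give $\bar\varphi>\min X$, and by compactness the gap is bounded below. Since $m_L\le\min X+L^{-1}\log(b/c_0)$, it remains to take $L$ large.
\end{proof}

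\section{Uniqueness fails exactly on $Z$}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The numbers $m$, $N_0$ and $k$ depend only on $Z$ and $b$. Choose a rational $\kappa>0$ which is small in terms of these, and take $D$ from Proposition \ref{prop:D} with $\kappa'=c_*\kappa/(2k+2)$. Then choose a small $\delta$, take $q=p+\mu\ell_\lam$ from Proposition \ref{prop:pen}, and finally choose a small rational $\eps>0$.

The spins of our system are the pairs $(\xi,s)$, where $\xi\in\{-1,2,-2/3,3\}$ and $s$ is a spin of $(A,w_\delta)$. If exactly $j$ of the copies of $D$ have a background spin in $s$, put $\chi(s)=\kappa(j+1)/(k+1)$. The weight of $(\xi,s)$ is $\nu_{\chi(s)}(\xi)w_\delta(s)$, and the matrix is
\[
M_\lam\big((\xi,s),(\xi',t)\big)=(1+\theta\xi\xi')A(s,t)+\eps\big(\xi\,p(s)q(t)+\xi'q(s)p(t)\big).
\]
It is symmetric, rational and quadratic in $\lam$, and it is positive for small $\eps$. The weights are rational and do not depend on $\lam$.

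\step{Step 1: The recursion, and the case $\lam\in Z$.} Take a solution. Let ${\bf m}_v$ be the probability vector proportional to the weight times the product of the fields of the children of $v$. Put
\[
z_v(s)=\sum_\xi{\bf m}_v(\xi,s),\qquad y_v(s)=\sum_\xi\xi\,{\bf m}_v(\xi,s),\qquad\pi_v=\sum_sp(s)y_v(s).
\]
We apply the notation of Section \ref{sec:pen} to $(z_v)$. The field at $v$ is $\tilde f_v(t)(1+g_v(t)\xi')$, where
\begin{equation}\label{eq:field}
\tilde f_v=f_v+\eps\pi_vq,\qquad\tilde f_vg_v=\theta Ay_v+\eps\,q(f_v)\,p.
\end{equation}
For small $\eps$, $g_v$ takes values in $I$. With $\Phi_v(s)=\varphi_{\chi(s)}(g_{v1}(s),\ldots,g_{vb}(s))$ we have
\begin{equation}\label{eq:zy}
z_v(s)\propto w_\delta(s)\prod_i\tilde f_{vi}(s)\cdot\E_{\chi(s)}\prod_i(1+g_{vi}(s)\xi),\qquad\theta y_v=z_v\Phi_v.
\end{equation}

If $\lam\in Z$, take a perfect solution from Lemma \ref{lem:perfect}. It has $q(f_v)=0$ for all $v$, so together with $g\equiv0$ and $y\equiv0$ it satisfies (\ref{eq:field}) and (\ref{eq:zy}). Siblings carry different fields, so the Gibbs measure is not unique.

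From now on $\lam\in[0,1]\setminus Z$, and the solution is arbitrary.

\step{Step 2: A summed inequality.} In Steps 2 and 3 the constants do not depend on $\eps$, $\lam$ or the solution. The entries of all $P_v$ are bounded below. Put $a_v=\max_{i,s}|g_{vi}(s)|$ and $q_v=q(f_v)$. Since $p$ vanishes on $\LL$, (\ref{eq:zy}) gives
\[
|\pi_v|\le Ca_v,\qquad|\pi_v|\le C(d_v+\osc\Phi_v).
\]
Hence by (\ref{eq:field}),
\begin{equation}\label{eq:g}
g_v=P_v\Phi_v+\eps q_v\,\frac p{f_v}+O(\eps a_v^2+\eps^2a_v|q_v|).
\end{equation}
From (\ref{eq:g}), (\ref{eq:phi}) and (\ref{eq:zy}) respectively, we get, for a constant $\rho<1$,
\begin{align*}
\osc g_v&\le\rho\osc\Phi_v+C(a_v^2+\eps|q_v|),\\
\osc\Phi_v&\le\frac1b\sum_i\osc g_{vi}+Ca_v^2,\\
e_v&\le C\Big(a_v^2+\eps\sum_i|\pi_{vi}|\Big).
\end{align*}
The last line uses the fact that every $\nu_\chi$ has mean $0$. Summing over a finite subtree with (\ref{eq:shift}) gives
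\begin{equation}\label{eq:e}
\av e\le C\big(\av{a^2}+\eps\av{d+|q|}+1\big).
\end{equation}

Call $v$ {\em active} if $\min_{i,s}g_{vi}(s)\le g_-$. Take $\Lambda$ from Lemma \ref{lem:lyap} and put $L_v=\E\,\Lambda(g_v(t_v))$. We have $\Lambda'(P_v\Phi_v)=1+O(a_v)$. So (\ref{eq:g}) and Lemma \ref{lem:lyap}, applied to the rows of $P_v$, give for active $v$ and small $\eps$
\begin{align*}
L_v-\frac1b\sum_iL_{vi}&\ge ca_v^2+\eps q_v\beta_v-C(\eps a_v^2+\eps a_v|q_v|+\eps^2q_v^2)\\
&\ge\frac c2a_v^2+\eps q_v\beta_v-C'\eps^2|q_v|.
\end{align*}
Sum this over a finite subtree $S\ni o$ of active vertices, and apply Proposition \ref{prop:pen} and (\ref{eq:e}). For small $\eps$, and with new constants,
\begin{equation}\label{eq:master}
\Lambda(g_o(t_o))-\sum_{v\in\partial S}b^{-|v|}L_v\ \ge\ c\av{a^2}+c\,\eps\av{d+\far+|q|}-C\eps.
\end{equation}

\step{Step 3: The marginal phase is lost.} We show that
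\begin{equation}\label{eq:sick}
|g_v(t)-g_*|\le(C_*+1)\kappa\qquad\text{for all }v\text{ and }t.
\end{equation}
By (\ref{eq:g}), the supremum $\bar g$ of all $g_v(t)$ satisfies $\bar g\le\max_{\chi\le\kappa}\varphi_\chi(\bar g)+C\eps$. So $\bar g\le g_+$ for small $\eps$, by Lemma \ref{lem:fold}(a).

It suffices to prove the lower bound at the root. At an inactive vertex $\Phi_v\ge g_-$, and so $g_v\ge g_--C\eps$. We may therefore assume that the root is active. Let $S_\infty$ be its component in the set of active vertices. Let $m_n$ be the fraction of level $n$ which lies in $S_\infty$; this is a nonincreasing sequence. The left side of (\ref{eq:master}) is bounded, so
\begin{equation}\label{eq:finite}
\sum_{v\in S_\infty}b^{-|v|}\big(a_v^2+d_v+\far(v)+|q_v|\big)<\infty.
\end{equation}

Suppose that $\lim m_n>0$. Fix $N$, and choose a uniform vertex of $S_\infty$ at level $n$. Since $m_n-m_{n+N}\to0$, its subtree of depth $N$ lies in $S_\infty$ with probability tending to $1$ as $n\to\infty$. By (\ref{eq:finite}), the sum of $a^2+d+\far+|q|$ over this subtree tends to $0$ in probability. By compactness there is then a solution with $a\equiv d\equiv q\equiv0$ and no far vertex. For it $\pi\equiv0$ and $e\equiv0$, so $(f_v)$ is a perfect solution. This contradicts Lemma \ref{lem:perfect}.

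Hence $m_n\to0$. Apply (\ref{eq:master}) to the first $n$ levels of $S_\infty$. All of $\partial S$ is inactive except for weight $m_n$. Letting $n\to\infty$ gives $\Lambda(g_o(t_o))\ge\Lambda(g_--C\eps)-C\eps$. Since $t_o$ is arbitrary, (\ref{eq:sick}) follows for small $\eps$.

\step{Step 4: The labels are lost.} From here on the constants in $O(\cdot)$ depend only on $b,m,N_0,k$, and not on $D$. Let $Q_v(\sigma',\sigma)\propto M_\lam(\sigma',\sigma){\bf m}_v(\sigma)$ be the transition matrix on the full spins. Let $Q_*$ be the product transition matrix which sends every copy of $D$ to $*$, moves each Ising spin by $(1+\theta\omega\omega')/2$, and moves $\xi'$ to $\xi$ with probability proportional to $(1+\theta\xi\xi')\nu_0(\xi)(1+g_*\xi)^b$.

We claim that, for small $\delta$ and $\eps$, (\ref{eq:sick}) implies the following two statements.
\begin{itemize}
\item Every field is proportional, up to factors $1+O(\kappa)$, to one fixed field.
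\item Every row of every $Q_v$ is within $O(\kappa)$ of the corresponding row of $Q_*$ in total variation.
\end{itemize}
By compactness it is enough to prove this for $\delta=\eps=0$. Then the Ising models are independent factors with constant fields, and we leave them out of the notation.

Put $\hat z_v=z_v+g_*y_v$, a positive vector. By (\ref{eq:field}), $A\hat z_v=f_v(1+g_*g_v/\theta)$. By Lemma \ref{lem:fold}(b),
\[
\hat z_v(s)\propto w_0(s)\big(1+c_*\chi(s)+O(\kappa^2)\big)\prod_iA\hat z_{vi}(s).
\]
So the distribution proportional to $A(t,\cdot)\hat z_v$ is the root marginal of a Gibbs measure for $k$ copies of $D$, on a tree of any depth, with parent spin $t$ and with the weights multiplied by the middle factor above.

Condition on the leaves and on all copies but one. Changing the spin of the remaining copy from signal to background raises $\chi$ by $\kappa/(k+1)$. For small $\kappa$ the hypothesis of (D4) thus holds, after scaling the factors. Hence the distribution above gives probability at least $1-k\kappa'=1-O(\kappa)$ to ${\bf s}_*=(*,\ldots,*)$. In particular $A\hat z_v(t)\propto(1+O(\kappa))A(t,{\bf s}_*)$. Together with (\ref{eq:sick}) this proves both statements, the fixed field being $(1+g_*\xi')A(t,{\bf s}_*)$.

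\step{Step 5: Contraction.} The $\xi$ factor of $Q_*$ has rank $2$. It is a partial derivative of the recursion (\ref{eq:phi}) at $g_*$, written for the logarithms of the fields, so its second eigenvalue is $\varphi_0'(g_*)/b<1/b$. The Ising factors have second eigenvalue $\theta<1/b$, and the remaining factor has rank $1$. So there is an $n$, independent of $\kappa$ and $D$, with $\osc(Q_*^nX)\le\frac14b^{-n}\osc X$ for all $X$.

Take two solutions, and let $X_v$ be the logarithm of the ratio of their fields at $v$. By Step 4, $\osc X_v=O(\kappa)$. Interpolating linearly between the logarithms of the fields of the children gives
\[
X_v=\bar Q_v\sum_iX_{vi}+\text{constant},
\]
where $\bar Q_v$ is the average of the interpolated transition matrices. Its rows are within $O(\kappa)$ of those of $Q_*$. Iterating $n$ times,
\[
\sup_v\osc X_v\le b^n\big(\tfrac14b^{-n}+O(n\kappa)\big)\sup_v\osc X_v\le\tfrac12\sup_v\osc X_v
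\]
for small $\kappa$. So the two solutions coincide, and the Gibbs measure is unique by Lemma \ref{lem:K}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aper}]
Call a finite set of at least two fields a {\em certificate} if each of its elements is the image under $F$ of a tuple from the set. A certificate lies in $\K$, and so implies non-uniqueness. For a rational matrix, the existence of a certificate of a given size is a first order sentence about the reals, which is decidable \cite{Ta}.

Take the set $Z$ used for Corollary \ref{cor:undec}. If every $M_{1/n}$ with $1/n\in Z$ had a certificate, we could list the machines which do not halt. So one of these matrices has none. For this matrix all solutions with finitely many values are equal to one and the same constant solution. A constant solution exists by Brouwer's theorem.
\end{proof}

\section{Unsolved problems}\label{sec:open}

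\subsection{Few spins}
The matrices above are very large, while for two spin values uniqueness is decidable.
\begin{Problem}
Is uniqueness on the regular tree decidable for systems with three spin values?
\end{Problem}

\subsection{Ferromagnets and antiferromagnets}
Our construction gives no control over the signs of the eigenvalues of $M_\lam$.
\begin{Problem}
Is uniqueness decidable for positive definite matrices? Is it decidable for antiferromagnetic matrices in the sense of \cite{GSV}, in which all eigenvalues but one are negative?
\end{Problem}

\subsection{Temperature}
The parameter $\lam$ in Theorem \ref{thm:main} is a coupling constant, and not a temperature.
\begin{Problem}
Which sets of inverse temperatures $\beta$ can be the non-uniqueness set of a family $M(s,t)=e^{-\beta H(s,t)}$, with $H$ a symmetric rational matrix?
\end{Problem}

\end{document}
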